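# A Littlewood–Paley theorem for Sobolev functions in spaces of homogeneous type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on every complete metric space with a doubling measure and a 2-Poincaré inequality, the Sobolev space $W^{1,p}$, $2\le p<\infty$, has a linear decomposition into localized pieces, with norm given by a square function. As consequences, complex interpolation between $L^p$ and $W^{1,p}$ gives the Triebel–Lizorkin spaces $F^\theta_{p,2}$, and $W^{1,p}$ is an isomorphic image of $L^p$. No curvature bound is assumed, and the Riesz transform may be unbounded on $L^p$. The proof is an induction on the number of independent Lipschitz coordinates available over a range of scales.

## 1. Introduction

In $\mathbb R^n$, Calderón's theorem identifies $W^{1,p}$ with the space of Bessel potentials of order one. It follows that $W^{1,p}$ is described by a square function, is the endpoint of the scale $F^\theta_{p,2}$, and is isomorphic to $L^p$. Potential spaces and their interpolation are also the route by which Jonsson and Wallin [JW] restrict Besov functions to subsets. Marcos [Ma] follows that route in Ahlfors regular spaces, for orders below a threshold $\alpha_0<1$.

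Below order one the metric theory is now well developed. Triebel–Lizorkin spaces are treated in [HMY, KYZ], real interpolation in [GKS], and traces in [SS]. At order one, under a Poincaré inequality, $W^{1,p}$ has a description by a supremum over scales [KYZ], which does not record cancellation between scales.

A square function description comes from the heat semigroup when the Riesz transform is bounded. This covers $p\le2$ and slightly beyond [CD, AC]. For larger $p$ it is equivalent to a gradient estimate for harmonic functions [AC, CJKS], which already fails for uniformly elliptic metrics on the plane. Hyde [Hy] characterizes the Sobolev space by harmonic approximation on RCD spaces. For large $p$ we know of no substitute for Calderón's theorem under doubling and a Poincaré inequality alone.

In this paper we prove one. Let $X$ be as in Section 2.1. The dyadic cubes $Q$, their sizes $\ell(Q)\le1$, the smoothing operator $\mathcal P_0$ and the sharp maximal functions $N_t$ are defined in Section 2. For a sequence $c=(c_\alpha)$ whose indices are attached to cubes $Q_\alpha$, put
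$$\mathcal Gc=\Big(\sum_\alpha|c_\alpha|^2\,1_{Q_\alpha}\Big)^{1/2}.$$

**Theorem 1.1 (Decomposition theorem).** *Let $2\le p<\infty$. There exist a constant $K$, functions $\psi_\alpha$ and linear functionals $c_\alpha$, with at most $K$ indices attached to each cube, such that for $2\le r\le p$:*

1. *$\psi_\alpha$ is supported within distance $K\ell(Q_\alpha)$ of $Q_\alpha$, and $|c_\alpha(f)|\le K\inf_{Q_\alpha}N_{\ell(Q_\alpha)}f$.*
2. *Every $f\in W^{1,r}$ satisfies $f=\mathcal P_0f+\sum_\alpha c_\alpha(f)\psi_\alpha$ and $\|\mathcal G(c(f))\|_r\le K\|\nabla f\|_r$.*
3. *Every sequence $c$ satisfies $\|\sum_\alpha c_\alpha\psi_\alpha\|_{W^{1,r}}\le K\|\mathcal Gc\|_r$.*

**Theorem 1.2 (Interpolation theorem).** *For $2\le p<\infty$ and $0<\theta<1$, $[L^p,W^{1,p}]_\theta=F^\theta_{p,2}$.*

**Theorem 1.3 (Isomorphism theorem).** *For $2\le p<\infty$, $W^{1,p}(X)$ is isomorphic to $L^p(0,1)$. In particular it has an unconditional basis.*

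These results apply, for instance, to every 2-admissible weight on $\mathbb R^n$ and to every complete manifold with two-sided Gaussian heat kernel bounds. The system in Theorem 1.1 depends on $p$ and may be redundant. We do not treat $p<2$, and we do not claim that the isomorphism in Theorem 1.3 is given by a kernel such as the one in [Ma].

The obstacle is that gradients of arbitrary Lipschitz bumps at different scales need not cancel. Suppose $j$ Lipschitz functions $Y$ are independent over a range of scales. We cut that range into blocks, ending a block when all the relevant functions have become nearly affine in $Y$. Inside a block one more function is independent, so induction on $j$ applies. Between blocks, the non-affine part decays geometrically and the slope behaves like a martingale.

Several ingredients are borrowed. Maximal charts come from Cheeger [Ch], the dimension count from Colding and Minicozzi [CM], and stopping time regions from David and Semmes [DS]. The slope martingale is modelled on the $Tb$ argument of [CJS], and the passage to interpolation on Frazier and Jawerth [FJ].

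Section 2 collects the preliminaries. Section 3 reduces Theorem 1.1 to an inductive step, which is proved in Section 4. Sections 5 and 6 contain the other two theorems.

## 2. Preliminaries

### 2.1 The geometric setting

Throughout, $(X,d,m)$ is a complete metric space with more than one point and a doubling Borel measure, supporting a weak $(1,2)$-Poincaré inequality for upper gradients. Such a space is proper and connected.

By [Ch] there is a linear, local, closed gradient $\nabla$ with values in some $\mathbb R^n$. It obeys the Leibniz rule, and $|\nabla f|$ is comparable to the minimal weak upper gradient. For $r\ge2$, $W^{1,r}$ consists of the $f\in L^r\cap W^{1,2}_{loc}$ with $\nabla f\in L^r$. Functions are real valued until Section 5.

By [KZ, HK] there are $1<q<2$ and $\lambda\ge1$ such that, for balls $B$ of radius $\rho$,
$$\Big(\fint_B|f-f_B|^2\Big)^{1/2}\lesssim\rho\Big(\fint_{\lambda B}|\nabla f|^q\Big)^{1/q}.\tag{2.1}$$
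We also use Friedrichs' inequality: $\|f\|_r\lesssim\rho\|\nabla f\|_r$ for $r\geq 2$, if $f$ vanishes outside $B$ and $3B\ne X$.

For bounded open $\Omega$, $W_0(\Omega)$ is the closure in $W^{1,2}$ of the functions with compact support in $\Omega$. Put
$$\operatorname{osc}(f;B)=\frac1\rho\fint_B|f-f_B|,\qquad N_tf(x)=\sup_{\rho\ge t}\operatorname{osc}(f;B(x,\rho)),\qquad Nf=\sup_{t>0}N_tf .$$
With $M$ the maximal operator and $M_qh=(M|h|^q)^{1/q}$, we have $Nf\lesssim M_q(\nabla f)$.

### 2.2 Dyadic cubes

Fix Christ's cubes [Cr], with ratio $\delta\le1/8$. For $k\ge0$, the open cubes of generation $k$ form a family $\mathcal D_k$ that partitions $X$ up to a null set and refines the earlier generations. A cube $Q\in\mathcal D_k$ has size $\ell(Q)=\delta^k$ and satisfies
$$B(z_Q,c_1\ell(Q))\subset Q\subset B(z_Q,C_1\ell(Q)).$$
Boundaries are thin: for some $\eta_0>0$, the points of $Q$ within $t\ell(Q)$ of $X\setminus Q$ have measure $\lesssim t^{\eta_0}m(Q)$. Cubes are understood to carry their generation. After multiplying $d$ by a constant, we may assume that $\operatorname{diam}X$ is as large as needed.

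A sequence $\nu_Q\ge0$ is **Carleson** if $\sum_{Q\subset Q_0}\nu_Q\lesssim m(Q_0)$ for all cubes $Q_0$. A family $\mathcal S$ is Carleson if $m(Q)1_{\mathcal S}(Q)$ is. The **children** $S'\in\operatorname{ch}S$ of $S\in\mathcal S$ are the maximal members of $\mathcal S$ properly below $S$. We write $S^\circ=S\setminus\bigcup S'$ and $[\![F]\!]_r=\|(\sum_S|F_S|^2)^{1/2}\|_r$.

**Lemma 2.1.** *Let $2\le r<\infty$.*

*(a) If $\nu$ is Carleson and $h,b_Q\geq 0$, then $\sum_{Q\subset Q_0}\nu_Q\inf_Qh\lesssim\int_{Q_0}h$, and*
$$\Big\|\sum(\nu_Q/m(Q))^{1/2}b_Q1_Q\Big\|_r\lesssim\Big\|\Big(\sum b_Q^21_Q\Big)^{1/2}\Big\|_r .$$

*(b) If $\mathcal S$ is Carleson, then $\|\sum_{\mathcal S}b_S1_{B(z_S,C\ell(S))}\|_r^r\lesssim_C\sum b_S^rm(S)$. Also $\|\sum F_S\|_r^r\lesssim\sum\|F_S\|_r^r$ if each $F_S\ge0$ is supported in $S$ and constant on each child of $S$.*

*(c) Let $\mathcal S$ be any finite family and let $F_S,G_S$ be supported in $S$, with $F_S$ constant on each grandchild of $S$. If $\|F_S\|_2\le\|G_S\|_2$ and $\|F_S\|_r\le\|G_S\|_r$ for all $S$, then $[\![F]\!]_r\lesssim[\![G]\!]_r$.*

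*(d) If $\sum_{Q_\alpha\subset Q_0}|c_\alpha|^2m(Q_\alpha)\le\int_{Q_0}h^2$ for all $Q_0$, then $\|\mathcal Gc\|_r\lesssim\|h\|_r$.*

These facts are standard. Part (a) is the Carleson embedding theorem and the dual of the $L^{r'}$ paraproduct bound. Part (b) follows from (a) by duality and the maximal theorem. Part (c) is the Burkholder–Rosenthal inequality [Bu], applied to even and odd levels separately:
$$[\![F]\!]_r^r\lesssim\Big\|\Big(\sum_S1_S\fint_SF_S^2\Big)^{1/2}\Big\|_r^r+\sum_S\|F_S\|_r^r .$$
The reverse inequality holds without the constancy assumption. Part (d) is Garsia's lemma [Ga].

### 2.3 Whitney smoothing

Let $(\varphi_Q)_{Q\in\mathcal D_k}$ be a partition of unity with $\varphi_Q$ supported in $B(z_Q,2C_1\ell(Q))$. Let $\beta_Q$ be a bump with compact support in $Q$ and mean $1$ on $Q$. Both are chosen with Lipschitz constant $\lesssim1/\ell(Q)$. For $Q\in\mathcal D_k$ define
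$$Z_kf=f-\sum_{P\in\mathcal D_k}f_P\beta_P,\qquad\mathcal P_kf=f-Z_k\Big(f-\sum_{P\in\mathcal D_k}f_P\varphi_P\Big),\qquad\Delta_Qf=Z_k\big(\varphi_Q(\mathcal P_{k+1}-\mathcal P_k)f\big).$$
The operator $\mathcal P_k$ preserves averages on $\mathcal D_k$, so $f=\mathcal P_0f+\sum_Q\Delta_Qf$.

Put $B_Q=B(z_Q,C_0\ell(Q))$ with $C_0$ large. Then $\Delta_Qf$ is supported in $B_Q$ and has mean zero on every cube of $\mathcal D_k$. It depends only on the averages of $f$ over the cubes of $\mathcal D_{k+1}$ inside $B_Q$. Both $\Delta_Qf$ and $\mathcal P_kf|_Q$ have Lipschitz constant $\lesssim\operatorname{osc}(f;B_Q)$. Letting $k\to\infty$ gives $|\nabla f|\lesssim Nf$ a.e.

Put $Q^\dagger=B(z_Q,C_2\ell(Q))$, where $C_2\gg C_0$, and fix $\Lambda\gg\lambda C_2$. For $i=1,2,3$ write
$$Q\Subset_iP\quad\text{if}\quad B(z_Q,2^{i-1}\Lambda\ell(Q))\subset P,$$
and abbreviate $\Subset_1$ to $\Subset$. If $Q\Subset P$, then $Q$ is a proper descendant of $P$. Moreover,
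$$\text{every proper descendant }Q'\text{ of a cube }Q\Subset P\text{ satisfies }Q'\Subset_3P.\tag{2.2}$$

The **Whitney cubes** $W\in\operatorname{Wh}(P)$ are the maximal cubes $W\Subset P$. They partition $P$ up to a null set. The balls $\lambda W^\dagger$ lie in $P$ and have bounded overlap. Define
$$\Pi^i_P=\sum_{Q\Subset_iP}\Delta_Q,\qquad E^i_P=I-\Pi^i_P,\qquad\omega_Pf=\sum_{W\in\operatorname{Wh}(P)}\operatorname{osc}(f;W^\dagger)1_W,$$
omitting the superscript when $i=1$. For a disjoint family $\mathcal L$, let $\Pi^i_{\mathcal L}$ and $\omega_{\mathcal L}$ be the corresponding sums, and let $E^i_{\mathcal L}=I-\Pi^i_{\mathcal L}$. By (2.1),
$$\omega_Pf\lesssim M_q(1_P\nabla f),\qquad\|\omega_Pf\|_r\lesssim\|\nabla f\|_{L^r(P)}\quad(r\ge2).$$

**Lemma 2.2.** *(i) $\Pi^i_Pf\in W_0(P)$. For $W\in\operatorname{Wh}(P)$, the restriction of $E^i_Pf$ to $B_W$ depends only on $f|_{W^\dagger}$. It lies in a space of bounded dimension and has Lipschitz constant $\lesssim\operatorname{osc}(f;W^\dagger)$.*

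*(ii) $N_t(E^i_{\mathcal L}f)\lesssim N_tf$ pointwise.*

*(iii) $E_P\Pi^2_P=0$, and $\Delta_Q\Pi^3_P=0$ unless $Q\Subset_2P$.*

*Proof.* We have $d(W,X\setminus P)\sim\Lambda\ell(W)$. Hence there are $k_1\le k_2$, differing from the generation of $W$ by an amount bounded independently of $\Lambda$, with the following property. Among the cubes $Q$ with $B_Q\cap B_W\neq\emptyset$, none of generation $<k_1$ and all of generation $\ge k_2$ satisfy $Q\Subset_iP$.

On $B_W$, therefore, $E_P^if$ equals $\mathcal P_{k_2}f$ minus a bounded number of terms $\Delta_Qf$ of comparable size. The same computation bounds the gradients of the partial sums of $\Pi^i_Pf$ by $M_q(1_P\nabla f)$, so these sums converge weakly in $W_0(P)$. This proves (i), and it also gives $\int_W|\Pi^i_Pf|\lesssim\int_{W^\dagger}|f-f_{W^\dagger}|$.

For (ii), let $B=B(x,\rho)$ with $\rho\ge t$. If $B$ meets a Whitney cube of size much larger than $\rho$, use the Lipschitz bound in (i). Otherwise, summing the last inequality gives $\int_B|\Pi^i_{\mathcal L}f|\lesssim\int_{CB}|f-f_{CB}|$.

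For (iii), note that $\Delta_Q\Delta_{Q'}\ne0$ forces $\ell(Q)\le\ell(Q')$ and $B_Q\cap B_{Q'}\ne\emptyset$. In that case $Q'\Subset_{i+1}P$ implies $Q\Subset_iP$. Also $\mathcal P_0\Delta_{Q'}=0$. ∎

Let $\partial P$ denote the family of cubes $Q\subset P$ that are not proper descendants of a Whitney cube of $P$. By (2.2) it contains every $Q\subset P$ that fails $Q\Subset_2P$.

Thin boundaries give $\sum_{Q\in\partial P}m(Q)\lesssim m(P)$. If $Q\subset Q_0\subset P$ and $Q\in\partial P$, then $Q\in\partial Q_0$. Hence
$$\mathcal S\text{ Carleson}\ \Longrightarrow\ \bigcup_{P\in\mathcal S}\partial P\text{ Carleson}.\tag{2.3}$$

### 2.4 Harmonic functions

A function $h$ is **harmonic** in $\Omega$ if $\int\nabla h\cdot\nabla\phi=0$ for all $\phi\in W_0(\Omega)$. Let $H_Pf$ be harmonic in $P$ with $f-H_Pf\in W_0(P)$. Put
$$d_Pf=(f-H_Pf)-\sum_{P'}(f-H_{P'}f),\qquad i_P(f)=\|\nabla d_Pf\|_2^2,$$
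where $P'$ runs over the cubes one generation below $P$. The functions $d_Pf\in W_0(P)$ have orthogonal gradients. By Friedrichs' inequality $f-H_Sf=\sum_{P\subset S}d_Pf$. Thus
$$\sum_{P\subset S}i_P(f)\le\|\nabla f\|^2_{L^2(S)} .$$
In particular $i_P(f)$ is a Carleson sequence when $f$ is Lipschitz. For vector functions we sum $i_P$ over the components.

**Lemma 2.3.** *Let $\mathcal L$ be a partition of $S$ into cubes. For $P\subset S$, put $w_P=\delta^k$ if $P$ lies $k\ge0$ generations below a Whitney cube of a member of $\mathcal L$, and $w_P=1$ otherwise. Then*
$$\|\omega_{\mathcal L}(f-H_Sf)\|_2^2\lesssim\sum_{P\subset S}w_P\,i_P(f).$$

*Proof.* Write $f-H_Sf=v+\sum_W(f-H_Wf)$, where $W$ runs over those Whitney cubes. Here $v$ is the sum of the $d_Pf$ with $P$ contained in no $W$. For this part use $\|\omega_{\mathcal L}v\|_2\lesssim\|\nabla v\|_2$ and orthogonality.

Neighbouring Whitney cubes have comparable size, so the other part contributes at most a constant times $\sum_W\ell(W)^{-2}\|f-H_Wf\|_2^2$. By Friedrichs' inequality,
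$$\ell(W)^{-1}\|f-H_Wf\|_2\lesssim\sum_{k\geq0}\delta^k\Big(\sum_{P\subset W,\ \ell(P)=\delta^k\ell(W)}i_P(f)\Big)^{1/2}.$$
Now apply the Cauchy–Schwarz inequality. ∎

For $Y=(Y_1,\dots,Y_j)$ with 1-Lipschitz components, define the matrix $\Gamma_Q=\Gamma_Q(Y)$ by
$$\langle\Gamma_Qa,a\rangle=\fint_Q|\nabla H_Q(a\cdot Y)|^2 .$$

**Lemma 2.4.** *For any family $\mathcal S$, the sequence $\sum_{S'\in\operatorname{ch}S}m(S')|\Gamma_{S'}-\Gamma_S|^2$, $S\in\mathcal S$, is Carleson. The constant does not depend on $\mathcal S$.*

*Proof.* Fix $a$, and give the process $\langle\Gamma_Sa,a\rangle$ the terminal value $|\nabla(a\cdot Y)|^2$ on $S^\circ$. Since $H_S$ minimizes energy, this is a bounded nonnegative submartingale $x_n$. It satisfies $\mathbb E_n(x_{n+1}-x_n)^2\le\mathbb E_nx_{n+1}^2-x_n^2$. Sum over $n$ and polarize. ∎

**Lemma 2.5.** *For each $\varepsilon>0$ there is $M_\varepsilon$ such that, for every cube $W$, the following hold for the functions $h$ harmonic in $W^\dagger$.*

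*(i) On a subspace of codimension at most $M_\varepsilon$, $\|\nabla h\|_{L^2(W)}\le\varepsilon\|\nabla h\|_{L^2(W^\dagger)}$.*

*(ii) There is a list of at most $M_\varepsilon$ 1-Lipschitz functions $\xi$ on $X$ such that every $h$ can be written on $W$ as $\sum\lambda_\xi\xi+h'$, with*
$$\sum|\lambda_\xi|\le M_\varepsilon\Big(\fint_{W^\dagger}|\nabla h|^2\Big)^{1/2},\qquad\|\nabla h'\|_{L^2(W)}\le\varepsilon\|\nabla h\|_{L^2(W^\dagger)} .$$

*Proof.* Cover $2B_W$ by balls of radius $\varepsilon'\ell(W)$ whose $\lambda$-dilates have bounded overlap. Require $h$ to have the same mean $c$ on all of them. Then (2.1) gives $\|h-c\|_{L^2(2B_W)}\lesssim\varepsilon'\ell(W)\|\nabla h\|_{L^2(W^\dagger)}$, and Caccioppoli's inequality gives (i).

For (ii), work in the closure of the harmonic gradients in $L^2(W^\dagger)$, whose elements are harmonic gradients on a smaller ball. Take an orthogonal basis $\nabla h_i$ of the orthogonal complement of the subspace in (i), normalized by $\fint_{W^\dagger}|\nabla h_i|^2=1$.

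Caccioppoli's inequality, (2.1) and Gehring's lemma [BB, Chapter 3] bound the $L^s$ averages of $\nabla h_i$ near $W$, for some structural $s>2$. Lipschitz truncation at height $T$ then gives $CT$-Lipschitz functions $g_i$ with $\fint_W|\nabla(h_i-g_i)|^2\lesssim T^{2-s}$. Take $T$ large and normalize the $g_i$. ∎

## 3. The decomposition theorem

Fix $p\ge2$. A **tree** $\mathcal T$ with top $R$ is a finite set of subcubes of $R$ which contains $R$ and is closed under passing to ancestors within $R$. Its **leaves** $\mathcal L$ are the maximal subcubes of $R$ not in $\mathcal T$, and they partition $R$. Put
$$\mathcal I(\mathcal T)=\{Q\Subset R:\ Q\Subset_2L\text{ for no leaf }L\},\qquad U_{\mathcal T}=\sum_{Q\in\mathcal I(\mathcal T)}\Delta_Q=\Pi_R-\Pi^2_{\mathcal L}.$$

A **$K$-frame** on $\mathcal T$ for an operator $V$ is a representation $Vf=\sum_\alpha c_\alpha(f)\psi_\alpha$, $f\in W^{1,2}_{loc}$, with linear $c_\alpha$. We require that $Q_\alpha\in\mathcal I(\mathcal T)$, that each cube carries at most $K$ indices, and that $\psi_\alpha\in W_0(R)$ is supported in $KB_{Q_\alpha}$. We also require:

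- **(F1)** $|c_\alpha(f)|\le K\inf_{Q_\alpha}N_{\ell(Q_\alpha)}f$.
- **(F2)** $\sum_{Q_\alpha\subset Q_0}|c_\alpha(f)|^2m(Q_\alpha)\le K\int_{Q_0}(Nf)^2$ for every cube $Q_0$.
- **(F3)** $\sum_\alpha|c_\alpha(f)|^2m(Q_\alpha)\le K\int_R|\nabla f|^2$.
- **(F4)** For every sequence $c$, $|\nabla\sum c_\alpha\psi_\alpha|$ has a majorant $\gamma$, supported in $R$ and constant on each Whitney cube of each leaf, with $\|\gamma\|_r\le K\|\mathcal Gc\|_r$ for $r=2,p$.

It suffices to check (F4) for finitely supported sequences.

By Lemma 2.2(iii), $U_{\mathcal T}=U_{\mathcal T}E^3_{\mathcal L}$. So in a frame for $U_{\mathcal T}$ we may replace $c_\alpha$ by $c_\alpha\circ E^3_{\mathcal L}$. By Lemma 2.2(i) and (ii), this preserves the definition with a larger $K$, and it improves (F3) to

- **(F3′)** $\sum_\alpha|c_\alpha(f)|^2m(Q_\alpha)\le K\|\omega_{\mathcal L}f\|_2^2$.

We always make this replacement.

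A **$(j,\kappa)$-chart** on $\mathcal T$ is a $j$-tuple $Y$ of 1-Lipschitz functions on $X$ with $\Gamma_Q(Y)\ge\kappa I$ for all $Q\in\mathcal T$. Every tree has the empty chart, with $j=0$.

**Proposition 3.1.** *For each $j\ge0$ and $\kappa>0$ there is $K$ such that $U_{\mathcal T}$ has a $K$-frame whenever $\mathcal T$ has a $(j,\kappa)$-chart.*

The proof is by downward induction on $j$. The next two lemmas start it.

**Lemma 3.2.** *Let $\mathcal S\subset\mathcal I(\mathcal T)$ be Carleson. For $Q\in\mathcal S$, let $V_Q$ be a linear operator whose range has bounded dimension and consists of functions in $W_0(R)$ supported in $CB_Q$. Assume*
$$\|\nabla V_Qf\|_\infty\lesssim\inf_Q\min(N_{\ell(Q)}f,\,h_f),\qquad\text{where }\|h_f\|_2\lesssim\|\nabla f\|_{L^2(R)} .$$
*Then $\sum_{\mathcal S}V_Q$ has a frame. This applies in particular to $V_Q=\Delta_Q$.*

*Proof.* Expand $V_Qf$ in an Auerbach basis of the range for the norm $\|\nabla\cdot\|_\infty$. Then (F1) is immediate, and (F2) and (F3) follow from Lemma 2.1(a).

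If $Q\in\mathcal I(\mathcal T)$ and $CB_Q$ meets a Whitney cube $W$ of a leaf, then $\ell(W)\lesssim\ell(Q)$. So the least majorant allowed in (F4) is $\lesssim\sum|c_\alpha|1_{C'B_{Q_\alpha}}$. Apply Lemma 2.1(b) and the inequality $\sum|c_\alpha|^r1_{Q_\alpha}\le(\mathcal Gc)^r$. ∎

**Lemma 3.3.** *There is a structural constant $j_0$ such that Proposition 3.1 holds for $j\ge j_0$ and all $\kappa$.*

*Proof.* For a structural integer $l$, every cube $Q$ has a descendant $Q'\Subset Q$ exactly $l$ generations below it. Let $Q\in\mathcal T$, and suppose that

- $|\Gamma_{Q'}-\Gamma_Q|\le\eta$, and
- the sum of $i_P(Y)$ over the first $l$ generations in $Q$ is at most $\eta\,m(Q)$.

If $\eta$ is small in terms of $j$ and $\kappa$, then
$$\fint_{Q'}|\nabla H_Q(a\cdot Y)|^2\ge\frac14\fint_Q|\nabla H_Q(a\cdot Y)|^2>0\qquad(a\ne0).$$
Since $m(Q')\sim m(Q)$, Lemma 2.5(i) bounds $j$ by a structural constant.

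For larger $j$, one of the two conditions fails at every $Q\in\mathcal T$. Then $\mathcal T$ is Carleson, by Lemma 2.4 and the Carleson property of $i_P(Y)$. By (2.3), so is $\mathcal I(\mathcal T)\subset\mathcal T\cup\bigcup_{L\in\mathcal L}\partial L$. Apply Lemma 3.2. ∎

*Proof of Theorem 1.1, assuming Proposition 3.1.* For $R\in\mathcal D_0$, let $\mathcal T_R$ consist of its subcubes of generation less than $J$. Then
$$f=\mathcal P_0f+\sum_{R}\ \sum_{Q\subset R,\ Q\not\Subset R}\Delta_Qf+\sum_RU_{\mathcal T_R}f+\Pi^2_{\mathcal D_J}f .$$
The double sum runs over a Carleson family, and we expand it as in Lemma 3.2. To each $U_{\mathcal T_R}$ we apply Proposition 3.1 with $j=0$. The last term has $L^r$ norm $\lesssim\delta^J\|\nabla f\|_r$.

The resulting system satisfies item 1, uniformly in $J$. The bound in item 2 follows from (F2), Lemma 2.1(d) and $Nf\lesssim M_q(\nabla f)$. The gradient bound in item 3 follows from (F4) for $r=2,p$, and by interpolation in between. The supports and Friedrichs' inequality give
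$$\Big\|\sum_{Q_\alpha\in\mathcal D_k}c_\alpha\psi_\alpha\Big\|_r\lesssim\delta^k\|\mathcal Gc\|_r,\tag{3.1}$$
which completes item 3.

Pad with zeros so that the index set does not depend on $J$. Let $J\to\infty$ along an ultrafilter, taking weak limits of the $\psi_\alpha$ in $W^{1,p}$ and pointwise limits of the $c_\alpha$. All the bounds persist. The reproducing formula persists because, by (3.1), the tails of the series are small uniformly in $J$. ∎

## 4. The inductive step

Assume Proposition 3.1 for $j+1$ and all values of $\kappa$. Let $\mathcal T$ have top $R$ and a $(j,\kappa)$-chart $Y$. Constants may depend on $p,j,\kappa$. A small parameter $\varepsilon$ will be fixed in terms of these only, and the constants $C$ that multiply $\varepsilon$ below do not depend on it.

### The operators $T_S$

For $S\in\mathcal T$, let $S_t$ be the union of its Whitney cubes of size at least $t\ell(S)$. Since $H_S$ minimizes energy, $\fint_S|\nabla E_S(a\cdot Y)|^2\ge\kappa|a|^2$. The integrand is $\lesssim|a|^2$. By thin boundaries we can therefore fix $t$ so that
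$$\int_{S_t}|\nabla E_S(a\cdot Y)|^2\ge\tfrac\kappa2|a|^2m(S).$$

Let $a_S(u)\in\mathbb R^j$ minimize $\int_{S_t}|\nabla E_S(u-a\cdot Y)|^2$. It is linear in $u$, depends only on $E_Su|_S$, and satisfies $a_S(a\cdot Y+c)=a$. Moreover,
$$|a_S(u)|\lesssim\min\Big\{\Big(\fint_S(\omega_Su)^2\Big)^{1/2},\ \inf_SN_{\ell(S)}u,\ \Big(\fint_S|\nabla u|^q\Big)^{1/q}\Big\}.\tag{4.1}$$

Define
$$T_Su=u-\Pi_S(u-a_S(u)\cdot Y),\qquad e_S[u]=\omega_S(u-a_S(u)\cdot Y).$$
Thus $T_S$ changes $u$ by an element of $W_0(S)$, and on $S$
$$T_Su=a_S(u)\cdot Y+E_S(u-a_S(u)\cdot Y).$$
The last term has gradient $\lesssim e_S[u]$.

The **excess** $e_S[u]$ is sublinear in $u$, depends only on $u|_S$, and is unchanged by adding $a\cdot Y+c$. By (4.1) and Lemma 2.2(iii),
$$\|e_S[u]\|_r\lesssim\|\omega_Su\|_r\lesssim\|\nabla u\|_{L^r(S)}\quad(r\ge2),\qquad T_S\Pi^2_S=0.\tag{4.2}$$

### The stopping cubes

We build a finite family $\mathcal S\subset\mathcal T$, starting with $R$. Given $S\in\mathcal S$ and $W\in\operatorname{Wh}(S)$, form a list $\Xi_W$ of 1-Lipschitz functions on $X$. It contains the list from Lemma 2.5(ii). It also contains Lipschitz extensions of an Auerbach basis of $\{E_Su|_W\}$ modulo constants, for the Lipschitz seminorm.

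Call a cube $Q\in\mathcal T$ with $Q\subset W$ **flat** if
$$\Big(\fint_Qe_Q[\xi]^p\Big)^{1/p}\le\varepsilon/M_\varepsilon\qquad\text{for all }\xi\in\Xi_W,$$
where we take $M_\varepsilon\ge1$. The children of $S$ are the maximal flat cubes, so each satisfies $S'\Subset S$.

By the choice of the lists, (4.2), and the bounded overlap of the balls $W^\dagger$,
$$\Big\|\sum_{S'\in\operatorname{ch}S}e_{S'}[E_Sv]\Big\|_r\le C\varepsilon\|\omega_Sv\|_r\qquad(r=2,p),\tag{4.3}$$
$$\Big\|\sum_{S'\in\operatorname{ch}S}e_{S'}[h]\Big\|_2\le C\varepsilon\|\nabla h\|_{L^2(S)}\qquad(h\text{ harmonic in }S).\tag{4.4}$$

The **block** $\mathcal T_S$ is the tree of cubes of $\mathcal T$ that lie in $S$ and in no child of $S$. Its leaves $\mathcal L_S$ are the children of $S$ and the leaves of $\mathcal T$ lying in $S^\circ$. We have $\mathcal I(\mathcal T_S)\subset\mathcal I(\mathcal T)$, and by (2.2) a cube belongs to $\mathcal I(\mathcal T_S)$ for at most two $S$. Write $U_S=U_{\mathcal T_S}$.

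### Each block has a frame

We first claim that there are $\kappa_1>0$ and an integer $l$, depending also on $\varepsilon$, such that every non-flat $Q\in\mathcal T$ with $Q\subset W$ satisfies one of the following for some $\xi\in\Xi_W$:

- **(A)** $\inf_a\fint_Q|\nabla H_Q(\xi-a\cdot Y)|^2\ge\kappa_1$.
- **(B)** The sum of $i_P(Y)+i_P(\xi)$ over the first $l$ generations in $Q$ is at least $\kappa_1m(Q)$.

Suppose both fail for $\xi$, and put $z=\xi-a\cdot Y$ with the minimizing $a$. Then $|a|\lesssim1$. By (4.2) and Lemma 2.3 with $\mathcal L=\{Q\}$,
$$\|e_Q[\xi]\|_2^2\lesssim\|\nabla H_Qz\|^2_{L^2(Q)}+\sum_{P\subset Q}w_Pi_P(z).$$
The first term and the first $l$ generations contribute $\lesssim\kappa_1m(Q)$. A deeper cube either has $w_P\le\delta^{l/2}$ or lies within $C\delta^{l/2}\ell(Q)$ of $X\setminus Q$. Since $|\nabla z|\lesssim1$, the deeper cubes contribute $o(1)\,m(Q)$ as $l\to\infty$. Finally $e_Q[\xi]\lesssim1$, so smallness in $L^2$ gives smallness in $L^p$. This proves the claim.

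The cubes satisfying (B) form a Carleson family. Let $\mathcal K$ be the set of cubes $Q\in\mathcal T_S$, $Q\Subset S$, that satisfy (A). For each of them there is $\xi$ with $\Gamma_Q(Y,\xi)\ge2\kappa' I$, where $\kappa'>0$ is uniform.

Take the maximal cubes of $\mathcal K$ as the first **tops**. For a top $R'\subset W$, let $\mathcal T(R')$ be the largest tree in $\mathcal T_S$ with top $R'$ on which
$$|\Gamma_Q(Y,\Xi_W)-\Gamma_{R'}(Y,\Xi_W)|\le\kappa' .$$
As new tops, take the maximal cubes of $\mathcal K$ that are $\Subset$ a leaf of $\mathcal T(R')$, and continue.

Each $\mathcal T(R')$ has a $(j+1,\kappa')$-chart, so $U_{\mathcal T(R')}$ has a frame by the inductive hypothesis. A leaf that contains a new top belongs to $\mathcal T_S$, so the matrix has moved by more than $\kappa'$ there. By Lemma 2.4, applied to the tops together with these leaves, the tops form a Carleson family. Hence so do all the leaves of the trees $\mathcal T(R')$, and by (2.3) so do their Whitney cubes.

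By (2.2), the sets $\mathcal I(\mathcal T(R'))$ are disjoint subsets of $\mathcal I(\mathcal T_S)$. Let $Q\in\mathcal I(\mathcal T_S)$ belong to none of them. There are three cases.

- If $Q\notin\mathcal T_S$, then $Q\in\partial L$ for some $L\in\mathcal L_S$.
- If $Q\in\mathcal T_S\setminus\mathcal K$, then $Q$ is not flat, so it satisfies (B).
- If $Q\in\mathcal K$, let $R'$ be the smallest top containing it. By minimality, $Q$ is not $\Subset$ any leaf of $\mathcal T(R')$. Hence $Q\not\Subset R'$, and $Q\in\partial R'$.

So these remaining cubes form a Carleson family, and Lemma 3.2 gives a frame for the sum of their $\Delta_Q$. We check that its union with the frames of the $U_{\mathcal T(R')}$ is a frame for $U_S$.

Property (F1) is clear. For (F3), sum (F3′) over the tops. The oscillation attached to a Whitney cube is at most a constant times the infimum of $M_q(1_S\nabla f)$ on it, so Lemma 2.1(a) applies.

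For (F2), the tops $R'\subset Q_0$ are handled in the same way, with $Nf$. Among the tops properly above $Q_0$, only the smallest has indices inside $Q_0$, by (2.2), and for it we use its own (F2).

For (F4), the majorant $\gamma_{R'}$ is constant on each later top inside $R'$. By Lemma 2.1(b),
$$\Big\|\sum_{R'}\gamma_{R'}\Big\|_r^r\lesssim\sum_{R'}\|\mathcal Gc^{R'}\|_r^r\le\|\mathcal Gc\|_r^r ,$$
where $c^{R'}$ is the part of $c$ belonging to $\mathcal T(R')$. This sum of majorants is constant on the Whitney cubes of the members of $\mathcal L_S$, as required.

We denote the resulting frame for $U_S$ by $(\psi^S_\alpha,c^S_\alpha)$.

### The reproducing formula

Give $R$ level $0$, its children level $1$, and so on. For functions $h_S\in W_0(S)$, $S\in\mathcal S$, define
$$u^0=h_R,\qquad u^n=\Big(\prod_{\operatorname{level}S=n}T_S\Big)u^{n-1}+\sum_{\operatorname{level}S=n}h_S .\tag{4.5}$$
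The factors act on disjoint cubes. The sequence stabilizes at a function $\Sigma(h)\in W_0(R)$, which is linear in $h$.

Given $f$, put
$$g=\Pi_Rf,\qquad z_R=f,\qquad z_S=g-a_S(g)\cdot Y\quad(S\ne R),$$
and take $h_S=U_Sz_S$. We claim that, on each $S$ of level $n$,
$$u^n=g-\Pi^2_{\mathcal L_S}z_S .$$
For $n=0$ this is the definition of $U_R$. If it holds on $S$, then (4.2) gives, on a child $S'$,
$$T_{S'}u^n=T_{S'}g=g-\Pi_{S'}z_{S'} .$$
Adding $U_{S'}z_{S'}$ proves the claim on $S'$.

Each leaf $L$ of $\mathcal T$ lies in $S^\circ$ for exactly one $S=S(L)$. Hence $\Sigma(h)=g-\sum_L\Pi^2_Lz_{S(L)}$, that is,
$$U_{\mathcal T}f=\Sigma\big((U_Sz_S)_S\big)-\sum_{L:\,S(L)\ne R}\Pi^2_L\big(E_Rf+a_{S(L)}(g)\cdot Y\big).\tag{4.6}$$

The leaves in the last sum are disjoint, belong to $\mathcal I(\mathcal T)$, and each lies in one Whitney cube of $R$. By Lemma 2.2 and (4.1), Lemma 3.2 applies to that sum, with $h_f=\omega_Rf+M_q(\nabla g)$.

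For the first term we take the functionals $f\mapsto c^S_\alpha(z_S)$. The corresponding function is the value of $\Sigma$ when $h_S=\psi^S_\alpha$ and all other inputs vanish.

These functions have the required supports. Let $\psi=\psi^S_\alpha$, $Q=Q_\alpha$ and $S'\in\operatorname{ch}S$. Since $d(z_Q,X\setminus S')<2\Lambda\ell(Q)$, every $W\in\operatorname{Wh}(S')$ for which $W^\dagger$ meets the support of $\psi$ has $\ell(W)\lesssim\ell(Q)$.

If one such $W$ lies in $S'_t$, then all of $S'$ is within $C\ell(Q)$ of $Q$. Otherwise $a_{S'}(\psi)=0$, and $T_{S'}\psi$ vanishes on the other Whitney cubes of $S'$. The later operators act inside single Whitney cubes of $S'$, so they do not change this.

### Boundedness of the coefficients

By Lemma 2.2(ii) and (4.1), $N_tz_S\lesssim N_tf$ on $S$ for $t\le\ell(S)$. This gives (F1). The main estimate is
$$\sum_{S\in\mathcal S,\ S\subset S_0}\|\omega_{\mathcal L_S}z_S\|_2^2\lesssim\int_{S_0}|\nabla g|^2\qquad(S_0\in\mathcal S,\ S_0\ne R).\tag{4.7}$$

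Let $\iota_S(v)=\sum_{P\subset S}w^S_Pi_P(v)$, with the weights of Lemma 2.3 for the partition $\mathcal L_S$. A grandchild of $S$ lies in a Whitney cube of a child of $S$. So, for fixed $P$, the weights $w^S_P$ decay geometrically as $S$ ascends through $\mathcal S$, and $\sum_Sw_P^S\lesssim1$.

It follows that $\iota_S(Y)$ is a Carleson sequence. By (4.1) and Lemma 2.1(a),
$$\sum_{S\subset S_0}\iota_S(z_S)\lesssim\sum_{S\subset S_0}\big(\iota_S(g)+|a_S(g)|^2\iota_S(Y)\big)\lesssim\int_{S_0}|\nabla g|^2 .\tag{4.8}$$

Put $D_S=\|e_S[g]\|_2^2=\|\omega_Sz_S\|_2^2$ and $h=H_Sz_S$. Since $E_Sz_S-z_S\in W_0(S)$, energy minimization gives $\|\nabla h\|^2_{L^2(S)}\lesssim D_S$. Split $z_S=h+(z_S-h)$. By Lemma 2.3,
$$\|\omega_{\mathcal L_S}z_S\|_2^2\lesssim D_S+\iota_S(z_S).$$
For a child $S'$ we have $e_{S'}[g]=e_{S'}[z_S]$. So (4.4), (4.2) and Lemma 2.3 give
$$\sum_{S'\in\operatorname{ch}S}D_{S'}\le C\varepsilon^2D_S+C\iota_S(z_S).$$
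We require $C\varepsilon^2\le1/2$. Summing over $S\subset S_0$, and using $D_{S_0}\lesssim\int_{S_0}|\nabla g|^2$ and (4.8), we obtain (4.7).

Now (F3) follows from (F3′) for the blocks, (4.7), and $\|\nabla g\|_2\lesssim\|\nabla f\|_{L^2(R)}$. The block of $R$ is covered by its own (F3).

For (F2), the blocks with $S\subset Q_0$, $S\neq R$, contribute $\lesssim\int_{Q_0}|\nabla g|^2\lesssim\int_{Q_0}(Nf)^2$. By (2.2), at most two other blocks have indices inside $Q_0$. For these we use their own (F2), together with $Nz_S\lesssim Nf$ on $S$.

### Boundedness of the synthesis

Let $r\in\{2,p\}$, let $c=(c^S_\alpha)$ be finitely supported, and put $h_S=\sum_\alpha c^S_\alpha\psi^S_\alpha$. Let $\gamma_S$ be the majorant of $|\nabla h_S|$ given by (F4) for the block. It is constant on the grandchildren of $S$, so Lemma 2.1(c) gives
$$[\![\gamma]\!]_r\lesssim\|\mathcal Gc\|_r .\tag{4.9}$$

Consider the recursion (4.5). For $S$ of level $n\ge1$ put
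$$a_S=a_S(u^{n-1}),\qquad e_S=e_S[u^{n-1}],\qquad\rho_S=E_S(u^{n-1}-a_S\cdot Y),$$
and let all three vanish for $S=R$. On $S$ we then have
$$u^n=a_S\cdot Y+\rho_S+h_S,\qquad|\nabla(\rho_S+h_S)|\lesssim\sigma_S:=e_S+\gamma_S .\tag{4.10}$$

*The excess.* For a child $S'$, $e_{S'}\le e_{S'}[\rho_S]+e_{S'}[h_S]$. The functions $\sum_{S'}e_{S'}[\rho_S]$ and $\sum_{S'}e_{S'}[h_S]$ are constant on the grandchildren of $S$. By (4.3), (4.2) and Lemma 2.1(c),
$$[\![e]\!]_r\le C\varepsilon[\![e]\!]_r+C[\![\gamma]\!]_r .$$
We require $C\varepsilon\le1/2$, and this fixes $\varepsilon$. All these quantities are finite, so
$$[\![\sigma]\!]_r\lesssim\|\mathcal Gc\|_r.\tag{4.11}$$
With $\bar\sigma_S=(\fint_S\sigma_S^2)^{1/2}$, Lemma 2.1(c) gives the same bound for $[\![\bar\sigma_S1_S]\!]_r$.

*The slope.* Let $y_S=H_SY$, and for $S$ of level $n$ define
$$A_S=\Gamma_S^{-1}\fint_S\nabla u^n\cdot\nabla y_S\in\mathbb R^j .$$
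Then $A_R=0$, and $|A_S-a_S|\lesssim\bar\sigma_S$ by (4.10). The function $w=u^n-A_S\cdot Y$ satisfies
$$|\nabla w|\lesssim\sigma_S+\bar\sigma_S\ \text{ on }S,\qquad\int_S\nabla w\cdot\nabla y_S=0 .$$

On a child $S'$, the difference $u^{n+1}-u^n$ agrees with an element of $W_0(S')$. Therefore
$$A_{S'}-A_S=\Gamma_{S'}^{-1}\fint_{S'}\nabla w\cdot\nabla y_{S'} .$$
Consequently $F_S=\sum_{S'}(A_{S'}-A_S)1_{S'}$ satisfies $\|F_S\|_s\lesssim\|\sigma_S\|_s$ for $s=2,p$.

Let $\hat y_S$ equal $y_{S'}$ on each child $S'$, and $Y$ elsewhere. The last two displays give
$$\sum_{S'}m(S')\Gamma_{S'}(A_{S'}-A_S)=\int_S\nabla w\cdot\nabla(\hat y_S-y_S)-\int_{S^\circ}\nabla w\cdot\nabla Y .$$
Replace $\Gamma_{S'}$ by $\Gamma_S$ on the left and estimate all errors by the Cauchy–Schwarz inequality. The mean $\mu_S=\fint_SF_S$ then satisfies $|\mu_S|\lesssim\bar\sigma_S(\nu_S/m(S))^{1/2}$, where
$$\nu_S=\|\nabla(\hat y_S-y_S)\|_2^2+m(S^\circ)+\sum_{S'}m(S')|\Gamma_{S'}-\Gamma_S|^2 .$$
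This sequence is Carleson. The first term telescopes by orthogonality, the sets $S^\circ$ are disjoint, and Lemma 2.4 covers the last term.

The functions $F_S-\mu_S1_S$, summed by levels, are martingale differences. By the inequalities of Doob and Burkholder, Lemma 2.1(a) and (c), and (4.11),
$$\big\|\sup_S|a_S|1_S\big\|_r\lesssim[\![F]\!]_r+\Big\|\sum_S|\mu_S|1_S\Big\|_r+[\![\bar\sigma_S1_S]\!]_r\lesssim\|\mathcal Gc\|_r .$$

*Conclusion.* On $S^\circ$ the recursion stops changing after level $n$. So (4.10) gives
$$|\nabla\Sigma(h)|\lesssim\sum_S(|a_S|+\sigma_S)1_{S^\circ}.$$
The right side is constant on the Whitney cubes of the leaves of $\mathcal T$, and its $L^r$ norm is $\lesssim\|\mathcal Gc\|_r$. This is (F4).

By continuity, (4.6) is now a frame for $U_{\mathcal T}$. Proposition 3.1 and Theorem 1.1 are proved. ∎

## 5. Interpolation results

We now complexify all spaces. For $0<\theta<1$, the space $F^\theta_{p,2}$ has the norm
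$$\|f\|_p+\Big\|\Big(\sum_{k\ge0}\delta^{2k(1-\theta)}\operatorname{osc}(f;B(\cdot,\delta^k))^2\Big)^{1/2}\Big\|_p .$$
This is the usual Triebel–Lizorkin space [MY, GKZ], and $W^{1,p}$ is dense in it. For $0<\theta\le1$, let $\mathbf f^\theta$ be the space of sequences with norm $\|\mathcal G(\ell(Q_\alpha)^{1-\theta}c_\alpha)\|_p$.

**Lemma 5.1.** *The maps $f\mapsto c(f)$ and $c\mapsto\sum c_\alpha\psi_\alpha$ of Theorem 1.1 are bounded from $F^\theta_{p,2}$ to $\mathbf f^\theta$ and from $\mathbf f^\theta$ to $F^\theta_{p,2}$, respectively.*

*Proof.* For $x\in Q_\alpha\in\mathcal D_k$, item 1 of the theorem gives
$$|c_\alpha(f)|\lesssim Mf(x)+\sum_{0\le i\le k}\operatorname{osc}(f;B(x,\delta^i)).$$
Multiply by $\delta^{k(1-\theta)}$ and use Young's inequality in $\ell^2$. This proves the first bound.

For the second, put $f_k=\sum_{Q_\alpha\in\mathcal D_k}c_\alpha\psi_\alpha$ and $b_k=\sum_{Q_\alpha\in\mathcal D_k}|c_\alpha|1_{Q_\alpha}$. The supports, the bound $\|\psi_\alpha\|_1\lesssim\ell(Q_\alpha)m(Q_\alpha)$, and (2.1) give
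$$\operatorname{osc}(f_k;B(x,\delta^i))\lesssim\begin{cases}\delta^{k-i}Mb_k(x),&i\le k,\\ M_q(\nabla f_k)(x),&i>k.\end{cases}$$
By Young's inequality and the Fefferman–Stein inequality, it remains to bound
$$\Big\|\Big(\sum_k\delta^{2k(1-\theta)}|\nabla f_k|^2\Big)^{1/2}\Big\|_p .$$
This follows from Khintchine's inequality and item 3, applied to the sequences $\pm\delta^{k(1-\theta)}c_\alpha$. The $L^p$ norm of $\sum f_k$ is controlled by summing (3.1), applied to each generation. ∎

*Proof of Theorem 1.2.* Add to $c(f)$ the averages $(f_Q)_{Q\in\mathcal D_0}$, which determine $\mathcal P_0f$. By Theorem 1.1, Lemma 5.1 and density, the same pair of maps makes $F^s_{p,2}$ a retract of $\ell^p\oplus\mathbf f^s$ for every $0<s<1$, and $W^{1,p}$ a retract of $\ell^p\oplus\mathbf f^1$.

The spaces $\mathbf f^s$ are complemented in weighted $L^p(\ell^2)$ spaces by averaging over cubes, so they form a complex interpolation scale. Hence
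$$[F^s_{p,2},W^{1,p}]_\eta=F^{(1-\eta)s+\eta}_{p,2}\qquad(0<s,\eta<1).\tag{5.1}$$

For small $s>0$ it is known that $[L^p,F^s_{p,2}]_{1/2}=F^{s/2}_{p,2}$. This follows from the Calderón reproducing formula and the identity $L^p=F^0_{p,2}$ in [HMY]. Combining it with (5.1), Wolff's theorem [Wo] gives $[L^p,W^{1,p}]_s=F^s_{p,2}$ for small $s$. Reiteration and (5.1) then give all $\theta$. ∎

## 6. The isomorphism theorem

*Proof of Theorem 1.3.* By Theorem 1.1, $W^{1,p}$ is isomorphic to a complemented subspace of $\ell^p\oplus\mathbf f^1$, and hence of $L^p(0,1)$.

By [JMST, Theorem 9.1], every subspace of $L^p$ isomorphic to $L^p$ contains a further copy of $L^p$ that is complemented in $L^p$. By Pełczyński's decomposition method, it therefore suffices to show that $W^{1,p}$ contains a copy of $L^p$.

Fix $R\in\mathcal D_0$. Since $m$ has no atoms, we can choose finite unions of cubes $A_I\subset R$, indexed by the dyadic intervals $I\subset[0,1]$, which split as the intervals do and satisfy $m(A_I)\sim|I|\,m(R)$. For large $k$ put
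$$f_{I,k}=\delta^k\sum_{Q\in\mathcal D_k,\ Q\subset A_I}\beta_Q .$$
Then $|\nabla f_{I,k}|\lesssim1_{A_I}$. Together with Friedrichs' inequality on each $Q$, this gives $\fint_{A_I}|\nabla f_{I,k}|\gtrsim1$. Also $f_{I,k}\to0$ uniformly, so $\nabla f_{I,k}\to0$ weakly in $L^p$.

Choose $k=k_I$ successively so that the gradients of $f_I=f_{I,k_I}$ are equivalent to a block basis of an unconditional basis of $L^p(X;\mathbb R^n)$. Then
$$\Big\|\sum_Ia_If_I\Big\|_{W^{1,p}}\sim\Big\|\Big(\sum_I|a_I\nabla f_I|^2\Big)^{1/2}\Big\|_p\sim\Big\|\Big(\sum_I|a_I|^21_{A_I}\Big)^{1/2}\Big\|_p .$$
The first equivalence uses the inequalities of Friedrichs and Khintchine. The second uses Stein's inequality for the filtration generated by the $A_I$. The last expression is equivalent to the $L^p(0,1)$ norm of the Haar series with coefficients $a_I$, so the $f_I$ span a copy of $L^p$. ∎
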